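\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\R}{\check R}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\cyc}[1]{\left\{#1\right\}}

\begin{document}

\title{Exact density of critical site percolation clusters\\ on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use an inhomogeneous solvable loop model to compute the mean number of clusters per site in critical site percolation on the triangular lattice. We obtain a closed expression on a cylinder of arbitrary circumference. In the plane the density, so far known numerically, equals $5/96-\sqrt3/(16\pi)$, and the leading finite size correction has the universal amplitude predicted by conformal field theory. The proof determines the first variation of a transfer matrix eigenvalue by interpolation. It needs no hypothesis on Bethe roots or on the degree of the groundstate.
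\end{abstract}
{\footnotesize\tableofcontents}

\section{Introduction}

The mean number of clusters per site plays the role of a free energy in percolation, and has been studied since the work of Sykes and Essam \cite{SE}. For critical bond percolation its value follows from the solution of the Potts model, on the square lattice \cite{TL} as well as on the triangular and honeycomb lattices \cite{BTA}. For site percolation on the triangular lattice the exact value has remained open. The scaling limit of that model is well understood \cite{Smirnov}, but the cluster density is a lattice dependent number which the scaling limit does not determine. In this paper we compute it, both in the plane and on every cylinder of circumference $L\geq2$.

Colour the sites of the triangular lattice black or white, independently and with equal probabilities. A cluster is a maximal connected set of sites of one colour. If $\mathcal C$ is the cluster of the origin, the density of black clusters is
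\begin{equation}
K=\sum_{s\geq1}\frac1s\ \mathbb P\bigl(\mathcal C\text{ is black and }|\mathcal C|=s\bigr).
\label{Kdef}
\end{equation}
Ziff, Finch and Adamchik \cite{ZFA} measured $K=0.0176255(5)$, and Mertens, Jensen and Ziff \cite{MJZ} improved this to $K=0.017625277368(2)$. It was also found in \cite{ZFA} that a finite system has a universal excess of clusters over the bulk value. On a cylinder of circumference $L$, conformal field theory predicts an excess of $5\sqrt3/(24L)$ per unit length \cite{ZFA,KZ}. We prove this prediction too.

Our method comes from the calculation by de Gier, Nienhuis and Ponsaing \cite{GNP} of the current across a strip in bond percolation. They attach a parameter to each column, find relations which a mean value obeys when the parameters are specialised, and recover the mean value by interpolation. This approach has been carried over to site percolation for the sum rule \cite{GN} and for the current \cite{FN}. In these works one interpolates in the column parameters, and control of the degree is the delicate point. We interpolate in the spectral parameter instead, where the degree is known in advance.

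The closest earlier results are the following. Povolotsky \cite{Pov} obtained cluster densities for bond percolation on a cylinder by linearising Baxter's $T$-$Q$ equation about the percolation point, and we borrow the idea of such a linearisation. Baxter \cite{Bax86} derived the free energy of the honeycomb O($n$) model by Bethe Ansatz. A formal differentiation of that free energy at $n=1$ leads to our value of $K$, although we have not seen this evaluation in the literature. We do not use Baxter's result. The transfer matrix of site percolation was analysed in \cite{MKP}, and we claim no novelty for its leading eigenvalue or for the functional relations of Section~\ref{sec:Trel}.

\section{The dilute loop model for site percolation}

We draw the triangular lattice as a square lattice in which every square has a diagonal from its south-west to its north-east corner. Rolling it up gives a cylinder with sites $(\mathbb Z/L\mathbb Z)\times\mathbb Z$. Throughout, $L\geq2$. In every triangle containing both colours we draw an arc joining the midpoints of its two bicoloured sides. These arcs form the loops which separate black from white clusters.

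\subsection{Cluster density}

Let $K_L$ be the limit, as $M\to\infty$, of the mean number of black clusters in $M$ consecutive rows divided by $LM$. Let $W_L$ be the same limit for the black clusters which wrap around the cylinder. The density $K_L$ is given by \eqref{Kdef} with the cylinder in place of the plane. Clusters of size $s\leq L-2$ have the same probabilities in both geometries, so that
\begin{equation}
K=\lim_{L\to\infty}K_L.
\label{Klim}
\end{equation}

Let $\nu_{\rm c}$ and $\nu_{\rm w}$ be the mean numbers of contractible and non-contractible loops per row. Make the first and last rows of a finite cylinder white, which changes all counts by $O(L)$, and close both ends with white discs. The clusters are then the vertices of a tree whose edges are the loops. The non-contractible loops form the path in this tree between the two discs, and the inner vertices of that path are the wrapping clusters. By colour symmetry,
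\begin{equation}
\nu_{\rm c}+\nu_{\rm w}=2L\,K_L,\qquad \nu_{\rm w}=2L\,W_L.
\label{loops}
\end{equation}

\subsection{Main result}

To state the result we define
\begin{equation}
m(\theta)=\sin\theta\,\sqrt{3+\sin^2\theta},\qquad
\beta(\theta)=\frac{\cos\theta}{1+\sin^2\theta+m(\theta)},
\end{equation}
and for $k=1,\ldots,L-1$,
\begin{equation}
\theta_k=\frac{\pi k}{L},\qquad m_k=m(\theta_k),\qquad \xi_k=(-1)^k\beta(\theta_k)^L.
\end{equation}
We will prove that for every $L\geq2$,
\begin{align}
K_L&=\frac3{32}+\frac1{4L^2}-\frac1{16L}\sum_{k=1}^{L-1}m_k\,\frac{1+\xi_k}{1-\xi_k},\label{KL}\\
W_L&=\frac1{4L^2}.\label{WL}
\end{align}
From \eqref{KL} we will deduce that
\begin{equation}
K=\frac5{96}-\frac{\sqrt3}{16\pi}=0.017625277369\ldots,\qquad
K_L=K+\frac5{16L^2}+O(L^{-4}).
\label{Kmain}
\end{equation}
When the triangles are equilateral, the rows are a distance $\sqrt3/2$ apart. The correction in \eqref{Kmain} is then an excess of $5\sqrt3/(24L)$ clusters per unit length, as predicted. The first values of \eqref{KL} are
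\[
K_2=\frac3{32},\qquad K_3=\frac5{96},\qquad K_4=\frac{19}{512},
\]
and all three agree with a direct row by row count.

\subsection{Inhomogeneous weights}
\label{sec:weights}

We embed the model in the dilute O($n$) model of Nienhuis \cite{Nien90}. Call the sides of a square W, S, N and E. A square carries one of nine tiles, each consisting of non-crossing arcs between the midpoints of its sides. The weights are
\begin{equation}
\begin{array}{ll}
\text{no arc}&\rho_1(u)=\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u),\\
\text{one arc, WN or SE}&\rho_2(u)=\sin2\lambda\sin(3\lambda-u),\\
\text{one arc, SW or NE}&\rho_3(u)=\sin2\lambda\sin u,\\
\text{one arc, WE or SN}&\rho_4(u)=\sin u\sin(3\lambda-u),\\
\text{arcs WN and SE}&\rho_5(u)=\sin(2\lambda-u)\sin(3\lambda-u),\\
\text{arcs SW and NE}&\rho_6(u)=\sin u\sin(u-\lambda).
\end{array}
\label{weights}
\end{equation}
A quarter turn of the square has the same effect as $u\to3\lambda-u$. When tiles are glued, an occupied side must meet an occupied side. A contractible loop has weight $n=-2\cos4\lambda$, and a non-contractible loop has a separate weight $\alpha$.

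Let $\R(u)$ be the weighted sum of the nine tiles, read as a map from the two lines (W,\,S) to the two lines (N,\,E). A subscript $i$ means that an operator acts from position $i$ onwards in a row of lines. We take from the literature the inversion and Yang--Baxter relations \cite{Nien90,MP},
\begin{align}
\R(u)\R(-u)&=\rho_5(u)\rho_5(-u),\label{unit}\\
\R_2(v)\R_1(u+v)\R_2(u)&=\R_1(u)\R_2(u+v)\R_1(v).\label{ybe}
\end{align}

We also need two simpler operators. The cap $U$ closes off two lines, which are either both empty or joined by an arc, with weight $1$ in each case. The triangle $V$ maps two lines to one. It is empty with weight $1$, or contains one of its three possible arcs with weight
\[
x=\frac1{2\cos\lambda}.
\]
Writing $U^\dagger$ and $V^\dagger$ for the mirror images, we read off from \eqref{weights} that
\begin{equation}
\begin{aligned}
\R(0)&=\rho_5(0),&\qquad \R(\lambda)&=\rho_1(\lambda)\,V_2V_1^\dagger,\\
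\R(3\lambda)&=\rho_5(0)\,U^\dagger U,&\qquad \R(2\lambda)&=\rho_1(\lambda)\,V^\dagger V,
\end{aligned}
\label{special}
\end{equation}
where $\rho_1(\lambda)=2\sin^22\lambda\cos\lambda$. In particular, at $u=\lambda$ a square splits into two triangles along its south-west to north-east diagonal. Percolation is the case $u=\lambda=\pi/3$, $\alpha=1$, for which $n=x=1$.

The transfer matrix $T(w)$ is a periodic row of $L$ squares, the $j$th of which has parameter $u=w-z_j$. It acts on link patterns. These are the non-crossing pairings of an even subset of the $L$ points on the top edge of a cylinder, taken up to isotopy. By the usual argument, \eqref{unit} and \eqref{ybe} imply that $T(w)$ and $T(w')$ commute.

\subsection{Infinite lattice and groundstate eigenvalue}

Put $\sigma=(-1)^L$ and $b=\sqrt3/2$, and let
\begin{equation}
\begin{gathered}
f(w)=\prod_{j=1}^L\sin(w-z_j),\qquad Q(w)=A(w)-B(w),\\
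A(w)=\prod_{j=1}^L\bigl(\sin(w-z_j)+b\bigr),\qquad B(w)=\prod_{j=1}^L\bigl(\sin(w-z_j)-b\bigr).
\end{gathered}
\end{equation}
None of these functions depends on $\lambda$.

Take first $\lambda=\pi/3$ and $\alpha=1$. Then $\rho_1=\rho_4=\rho_5+\rho_6=\sin^2u$ and $\rho_2=\rho_3=b\sin u$. If we fix the occupations of the sides S, W and E of a square, the compatible tiles have total weight $\sin^2u$ when W and E agree, and $b\sin u$ when they do not. Summing over a row amounts to taking the trace of a product of commuting $2\times2$ matrices. Hence the covector $\langle1|$ with all entries equal to one satisfies
\begin{equation}
\langle1|\,T(w)=f(w)\bigl(A(w)+B(w)\bigr)\langle1|.
\label{stoch}
\end{equation}
For $z=0$ and $w=\pi/3$ the matrix $T$ is therefore a multiple of a stochastic matrix. Every link pattern is sent to the empty one with positive probability, because the new row of sites may be monochromatic. So the eigenvalue in \eqref{stoch} is simple and strictly dominant there.

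From now on we set
\[
\lambda=\frac\pi3+\epsilon,\qquad \alpha=1+\alpha'\epsilon,
\]
with $\alpha'$ an arbitrary constant, and we keep $\epsilon$ and all $z_j$ small. The simple eigenvalue of $T(\pi/3)$ and its eigenvector continue analytically in $(\epsilon,z)$. By commutativity this vector is an eigenvector of every $T(w)$, and we call the eigenvalue $\Lambda(w)$. It is not annihilated by $\langle1|$, so that
\begin{equation}
\Lambda\big|_{\epsilon=0}=f\,(A+B).
\label{L0}
\end{equation}
The quantity we will compute is
\begin{equation}
\gamma(w)=\frac{D\Lambda(w)}{f(w)Q(w)},\qquad
D=\Bigl(\frac{\partial}{\partial\lambda}+\frac32\frac{\partial}{\partial w}\Bigr)\Big|_{\epsilon=0},
\label{gamma}
\end{equation}
where the derivative in $\lambda$ also acts on $\alpha$.

To relate $\gamma$ to percolation, take $z=0$ and $w=\lambda$. By \eqref{special},
\[
\langle1|T(\lambda)^M|\emptyset\rangle=\rho_1(\lambda)^{LM}\sum x^{N_{\rm t}}\,n^{N_{\rm c}}\,\alpha^{N_{\rm w}}.
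\]
The sum runs over the colourings of $M$ rows above a white row, and $N_{\rm t}$, $N_{\rm c}$, $N_{\rm w}$ count bicoloured triangles, contractible loops and non-contractible loops. Divided by $\Lambda(\lambda)^M$, the left hand side converges uniformly for small complex $\epsilon$, to a limit which equals $1$ at $\epsilon=0$. We may thus take the logarithmic derivative at $\epsilon=0$, divide by $M$ and let $M\to\infty$. The logarithmic derivatives of $\rho_1(\lambda)$, $x$ and $n$ are $-7/\sqrt3$, $\sqrt3$ and $-4\sqrt3$, and a row has on average $3L/2$ bicoloured triangles. This gives
\[
\frac{{\rm d}}{{\rm d}\lambda}\log\Lambda(\lambda)\Big|_{\epsilon=0}=-\frac{5\sqrt3}6L-4\sqrt3\,\nu_{\rm c}+\alpha'\nu_{\rm w}.
\]
Since $L\geq2$, both $B$ and $B'$ vanish at $w=\pi/3$. At that point we therefore have $\gamma=D\log\Lambda$ and $\partial_w\log\Lambda=\sqrt3L/2$, and so
\begin{equation}
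\gamma(\pi/3)\big|_{z=0}=-\frac{7\sqrt3}{12}L-4\sqrt3\,\nu_{\rm c}+\alpha'\nu_{\rm w}.
\label{expect}
\end{equation}

\section{Symmetries}

In this section we collect the periodicity and growth properties of $\Lambda$, and an identity for $Q$ which holds at the percolation point. An integer subscript on a function of $w$ will denote a shift,
\[
F_i(w)=F(w+i\lambda),\qquad i\in\mathbb Z.
\]
In formulas at $\epsilon=0$ this is a shift by a multiple of $\pi/3$.

\subsection{Symmetries of the eigenvalue}

Under $u\to u+\pi$ the weights $\rho_2$ and $\rho_3$ change sign and the others are invariant. These two weights belong to exactly those tiles in which one of W, E is occupied and the other is empty, and a periodic row contains an even number of such tiles. Hence $\Lambda(w+\pi)=\Lambda(w)$, and $\Lambda$ is a Laurent polynomial in $\e^{2\ii w}$ with exponents between $-L$ and $L$.

The extreme coefficients are explicit. As $u\to\pm\ii\infty$,
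\[
\frac{\rho_1}{\rho_4}\to1,\qquad \frac{\rho_2}{\rho_4},\frac{\rho_3}{\rho_4}\to0,\qquad
\frac{\rho_5}{\rho_4}\to-\e^{\pm2\ii\lambda},\qquad \frac{\rho_6}{\rho_4}\to-\e^{\mp2\ii\lambda}.
\]
In the limit the horizontal line of the row is either empty or occupied throughout. In the first case the row acts as the identity. In the second case the line meets every vertical strand in a Kauffman crossing \cite{Kauf} of the same type, with loop weight $n$. By the second Reidemeister move it can be slid past all arcs of the link pattern, and it becomes a non-contractible loop. Thus
\begin{equation}
\Lambda(w)\sim(1+\alpha)\prod_{j=1}^L\rho_4(w-z_j),\qquad w\to\pm\ii\infty.
\end{equation}
We have $D\rho_4=\tfrac32\sin3\lambda=0$. Since also $f(w+\pi)=\sigma f(w)$ and $Q(w+\pi)=-\sigma Q(w)$, it follows that
\begin{equation}
\gamma(w+\pi)=-\gamma(w),\qquad \gamma(w)=\bigl(\alpha'+o(1)\bigr)\frac{f(w)}{Q(w)}\quad\text{as }w\to\pm\ii\infty.
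\label{gsym}
\end{equation}

\subsection{Symmetries of $Q$}

Here $\epsilon=0$. The function $Q$ is a trigonometric polynomial of degree $L-1$, and has $L-1$ zeros $u_1,\ldots,u_{L-1}$ modulo $\pi$. For $z=0$ they are simple, lie on the imaginary axis, and are given by
\begin{equation}
\sin u_k=\ii b\cot\theta_k,
\label{roots}
\end{equation}
because then $(\sin u_k+b)/(\sin u_k-b)=\e^{-2\ii\theta_k}$. For small $z$ they remain simple and close to these values.

Let $H(w)=\prod_j\sqrt2\,\sin\frac12(w-z_j)$, so that $H_{i+6}=\sigma H_i$. Then
\begin{equation}
f=HH_3,\qquad A=H_1H_2,\qquad B=\sigma H_4H_5,
\label{Hfact}
\end{equation}
and consequently $Q_1=H_2H_3-HH_5$ and $Q_2=H_3H_4-\sigma HH_1$. From these expressions,
\[
H_4Q_1-H_2Q_2=\sigma HQ,\qquad H_1Q_1-\sigma H_5Q_2=H_3Q.
\]
Multiplying the two equations and dividing by $QQ_1Q_2$, we obtain
\begin{equation}
C:=\frac{A+B}{Q}=Y^{(1)}+Y^{(2)}-Y^{(0)},
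\label{CY}
\end{equation}
where
\[
Y^{(0)}=\frac{\sigma fQ}{Q_1Q_2},\qquad Y^{(1)}=\frac{f_1Q_1}{QQ_2},\qquad Y^{(2)}=\frac{\sigma f_2Q_2}{QQ_1}.
\]

For a function with $F(w+\pi)=-F(w)$ we define the cyclic sum
\begin{equation}
\cyc F=F-F_1+F_2 .
\end{equation}
It changes sign under $w\to w+\pi/3$. The operation $F\mapsto-F_1$ permutes $Y^{(0)}$, $Y^{(1)}$, $Y^{(2)}$ cyclically. For any $\pi$-periodic function $G$ we therefore have
\begin{equation}
\cyc{Y^{(1)}G}=\cyc{Y^{(0)}G_2},\qquad \cyc{Y^{(2)}G}=\cyc{Y^{(0)}G_1}.
\label{cycY}
\end{equation}

\section{Functional relations}

We now derive one condition on $\gamma$ at each of the points $w=z_j$. Until further notice the $z_j$ are small and generic, by which we mean that they are distinct and that $Q(z_j)\neq0$. Such points $z$ accumulate at $0$. Note that $B_1$ and $B_2$ vanish at $z_j$ when $\epsilon=0$, so that $Q_1=A_1$ and $Q_2=A_2$ are nonzero there.

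\subsection{Relations for the transfer matrix}
\label{sec:Trel}

Relations of the following kind are known from the fusion hierarchy \cite{MP} and from the off-diagonal Bethe Ansatz \cite{WYCS}. We include a derivation to fix the normalisations. It rests on two local identities,
\begin{align}
U_2\,\R_1(u+3\lambda)\R_2(u)&=\rho_5(u)\rho_5(-u)\,U_1,\label{cap}\\
V_2\,\R_1(u+2\lambda)\R_2(u)&=\kappa(u)\,\R(u+\lambda)\,V_1,\qquad \kappa(u)=\sin(3\lambda-u)\sin(2\lambda+u).\label{tri}
\end{align}
The first is \eqref{unit} after a quarter turn of one square. The second is proved in Appendix~\ref{app}.

A column of the double row $T(w+v)T(w)$ is the operator $\R_1(u+v)\R_2(u)$. Its three incoming lines are the upper horizontal line, the lower horizontal line and the vertical line. Take $w=z_j$ and $v=2\lambda$. By \eqref{special}, column $j$ equals $\rho_5(0)\rho_1(\lambda)V_1^\dagger V_1$, where the triangle $V_1$ fuses the two horizontal lines arriving from the left. Using \eqref{tri} we move this triangle leftwards through the other $L-1$ columns. Column $l$ is replaced by a single square with parameter $z_j-z_l+\lambda$, and contributes a factor $\kappa(z_j-z_l)$. The triangle returns to column $j$ from the right, where it produces $\rho_5(0)\rho_1(\lambda)V_2V_1^\dagger=\kappa(0)\R(\lambda)$.

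For $v=3\lambda$ the same argument applies to the cap, with \eqref{cap} in place of \eqref{tri}, and every column is replaced by the identity. In terms of the eigenvalue we have shown that at $w=z_j$,
\[
\Lambda\Lambda_2=\sigma f_{-3}f_2\,\Lambda_1,\qquad \Lambda\Lambda_3=f_{-3}f_{-2}f_2f_3 .
\]
For small $\epsilon$ the values $\Lambda_1(z_j)$ and $\Lambda_2(z_j)$ are nonzero by \eqref{L0}. We may thus rewrite these relations as
\begin{equation}
\Lambda=\sigma f_{-3}f_2\,t,\qquad \Lambda_3=\sigma f_3f_{-2}\,t^{-1},\qquad t=\frac{\Lambda_1}{\Lambda_2}\qquad(w=z_j).
\label{rel}
\end{equation}

\subsection{A comparison function}

Consider the function
\begin{equation}
\tL=\sigma\left(\frac{ff_{-3}\,QQ_{-3}}{Q_{-1}Q_{-2}}-\frac{f_{-2}f_{-3}\,Q_1}{Q_{-1}}-\frac{ff_{-1}\,Q_{-4}}{Q_{-2}}\right).
\label{tilde}
\end{equation}
It has the shape of a Bethe Ansatz eigenvalue \cite{VR}. However, we keep $Q$ fixed as $\lambda$ varies, and we allow $\tL$ to have poles. It is $\pi$-periodic in $w$, and analytic for small $\epsilon$ near the points $z_j+\frac\pi3\mathbb Z$. At $w=z_j$ we have $f=0$, and substitution gives
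\begin{equation}
\tL=-\sigma f_{-2}f_{-3}\frac{Q_1}{Q_{-1}},\qquad
\tL_3=-\sigma f_2f_3\frac{Q_{-1}}{Q_1},\qquad
\frac{\tL_1}{\tL_2}=-\frac{f_{-2}Q_1}{f_2Q_{-1}}.
\label{tildez}
\end{equation}
Hence $\tL$ also satisfies \eqref{rel}. At $\epsilon=0$ the three terms of \eqref{tilde} are $fQ$ times $-Y^{(0)}$, $Y^{(1)}$ and $Y^{(2)}$ respectively. By \eqref{CY} and \eqref{L0},
\begin{equation}
\tL=\Lambda\qquad\text{at }\epsilon=0.
\label{agree}
\end{equation}

We will need the first variation of $\tL$. The logarithmic derivatives $\phi=f'/f$ and $\psi=Q'/Q$ are $\pi$-periodic, and $DF_i=(i+\frac32)F_i'$ for $F=f,Q$. Differentiating \eqref{tilde} term by term gives
\[
\frac{2D\tL}{fQ}=Y^{(0)}(\psi_2-\psi_1)+Y^{(1)}(-3\phi-\phi_1+5\psi_1-\psi_2)+Y^{(2)}(3\phi+\phi_2+\psi_1-5\psi_2).
\]
Put $\chi=\frac32\phi-\psi$. By \eqref{cycY}, the cyclic sum of the right hand side is $2\cyc{Y^{(0)}(\chi_1-\chi_2)}$. By \eqref{CY} and \eqref{cycY}, this is also the value of $\cyc{C(\chi_2-\chi_1)}$. Therefore
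\begin{equation}
\Xi:=\cyc{\frac{D\tL}{fQ}}=\frac12\Bigl(C(\chi_2-\chi_1)+C_1\chi_2+C_2\chi_1-(C_1+C_2)\chi\Bigr).
\label{Xi}
\end{equation}

\subsection{Relations for $\gamma$}

Let $\Delta=\Lambda-\tL$. By \eqref{agree} we have $\Delta=\epsilon\,\delta(w)+O(\epsilon^2)$ with $\delta=D\Lambda-D\tL$. Fix $j$, and evaluate all functions at $w=z_j$ unless another argument is shown. Let $\tilde t=\tL_1/\tL_2$. Since $B_1=B_2=0$ at $\epsilon=0$,
\[
\frac t{\tilde t}=1+\epsilon\eta+O(\epsilon^2),\qquad \eta=\frac{\delta_1}{f_1Q_1}-\frac{\delta_2}{f_2Q_2}.
\]
Next, $f_{\pm3}=\pm3\epsilon\sigma f'+O(\epsilon^2)$, while at $\epsilon=0$ we have $Q_1=H_2H_3$ and $Q_2=H_3H_4$. Equations \eqref{tildez} and \eqref{Hfact} then give
\[
\tL=-3\epsilon f'A+O(\epsilon^2),\qquad \tL_3=3\epsilon f'B+O(\epsilon^2).
\]
Both $\Lambda$ and $\tL$ obey \eqref{rel}, and by periodicity a shift by $3\lambda$ is a shift by $3\epsilon$. It follows that
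\begin{align*}
\Delta(z_j)&=\tL\,(t/\tilde t-1)=-3\epsilon^2f'A\,\eta+O(\epsilon^3),\\
\Delta(z_j+3\epsilon)&=\tL_3\,(\tilde t/t-1)=-3\epsilon^2f'B\,\eta+O(\epsilon^3).
\end{align*}
The first line shows that $\delta(z_j)=0$. The second line minus the first is $3\epsilon^2\delta'(z_j)+O(\epsilon^3)$, and so $\delta'=f'Q\,\eta$. In other words, $\delta/(fQ)$ is regular at $z_j$ and its cyclic sum vanishes there. We have obtained $L$ conditions:
\begin{equation}
E:=\cyc\gamma-\Xi\quad\text{is regular and vanishes at }w=z_1,\ldots,z_L.
\label{conditions}
\end{equation}

\section{Solution}

\subsection{Degree}

The function $E$ is rational in $\e^{\ii w}$ and satisfies $E(w+\pi/3)=-E(w)$. By \eqref{gamma} and \eqref{Xi} its poles are at most simple, and lie among the points $z_j$ and $u_k$ modulo $\pi/3$. The poles at the $z_j$ are absent by \eqref{conditions}. Both $\gamma$ and $\Xi$ are $O(\e^{|{\rm Im}\,w|})$ at $\pm\ii\infty$. The expansions of $E$ there contain only odd powers of $\e^{3\ii w}$, so in fact $E=O(\e^{-3|{\rm Im}\,w|})$. Consequently
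\[
\e^{3\ii(L-2)w}\,E(w)\prod_{k=1}^{L-1}\sin3(w-u_k)
\]
is a polynomial in $\e^{6\ii w}$ of degree at most $L-2$. By \eqref{conditions} it has $L$ distinct zeros, and therefore
\begin{equation}
\cyc\gamma=\Xi .
\label{solved}
\end{equation}

This equation determines $\gamma$. The poles of $\gamma$ are the points $z_j$ and $u_k$ modulo $\pi$, all close to the imaginary axis. The shifted functions $\gamma_1$ and $\gamma_2$ are regular at these points, so $\gamma$ has the same residues there as $\Xi$. At $z_j$ the function $\chi$ has residue $3/2$ and $C_1=C_2=1$, so the residue of $\gamma$ is $-3/2$. At $u_k$ the function $\chi$ has residue $-1$ and $C$ has residue $2A/Q'$, so the residue of $\gamma$ is
\begin{equation}
r_k=\left[\frac A{Q'}(\chi_2-\chi_1)+\frac{C_1+C_2}2\right]_{w=u_k}.
\label{rk}
\end{equation}
By \eqref{gsym} and Liouville's theorem,
\begin{equation}
\gamma(w)=\sum_{k=1}^{L-1}\frac{r_k}{\sin(w-u_k)}-\frac32\sum_{j=1}^L\frac1{\sin(w-z_j)}+\alpha'\bigl(a_+\e^{\ii w}+a_-\e^{-\ii w}\bigr),
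\label{gammasol}
\end{equation}
where $a_\pm$ are the leading coefficients of $f/Q$ at $\mp\ii\infty$.

\subsection{Proof of the main result}

The quantities $u_k$, $r_k$, $a_\pm$ and $\gamma(\pi/3)$ are continuous at $z=0$, so we may now pass to the homogeneous limit. There $f/Q\sim\sin w/(2bL)$ at $\pm\ii\infty$, and the last term of \eqref{gammasol} becomes $\alpha'\sin w/(2bL)$.

We first evaluate \eqref{rk}. Write $c_k=\cos u_k$ and $d_k=\sqrt{3+\sin^2\theta_k}$. By \eqref{roots},
\begin{equation}
c_k=\frac{d_k}{2\sin\theta_k},\qquad c_k^2-\frac14=\frac3{4\sin^2\theta_k},\qquad
\frac32\,\frac{c_k}{c_k^2-\frac14}=m_k .
\label{ck}
\end{equation}
At $w=u_k$ we find
\[
\frac{B_1}{A_1}=\left(\frac{d_k-2\sin\theta_k+\ii\cos\theta_k}{d_k+2\sin\theta_k+\ii\cos\theta_k}\right)^L=\bigl(\e^{\ii\theta_k}\beta(\theta_k)\bigr)^L=\xi_k .
\]
Equation \eqref{Hfact} gives the identity $B_2/A_2=(B_1/A_1)(A/B)$. At $u_k$ we have $A/B=1$ and $(A/B)'=Q'/A$. Together with $Q_i=A_i(1-B_i/A_i)$ and $A_1/A_2=H_2/H_4$, this yields
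\[
C_1=C_2=\frac{1+\xi_k}{1-\xi_k},\qquad
\psi_1-\psi_2=\Bigl(\log\frac{H_2}{H_4}\Bigr)'+\frac{Q'}A\,\frac{\xi_k}{1-\xi_k}.
\]
The remaining ingredients at $u_k$ are elementary,
\[
\frac{Q'}A=\frac{2bL\,c_k}{c_k^2-\frac14},\qquad
\phi_1-\phi_2=\frac{bL}{c_k^2-\frac14},\qquad
\Bigl(\log\frac{H_2}{H_4}\Bigr)'=\frac{bL}{c_k+\frac12}.
\]
Substituting in \eqref{rk}, we get
\begin{equation}
r_k=-\frac3{4c_k}+\frac{c_k-\frac12}{2c_k}+\frac{\xi_k}{1-\xi_k}+\frac{1+\xi_k}{1-\xi_k}
=\frac32\,\frac{1+\xi_k}{1-\xi_k}-\frac1{c_k}.
\end{equation}

Under $k\to L-k$ the root $u_k$ changes sign while $r_k$ is unchanged. In \eqref{gammasol} at $w=\pi/3$ we may therefore replace $1/\sin(w-u_k)$ by its even part in $u_k$, which is $b\,c_k/(c_k^2-\frac14)$. Using \eqref{ck} and $\sum_k\sin^2\theta_k=L/2$, we arrive at
\begin{equation}
\gamma(\pi/3)=\frac{\sqrt3}2\left(\sum_{k=1}^{L-1}m_k\frac{1+\xi_k}{1-\xi_k}-\frac{2L}3\right)-\sqrt3L+\frac{\alpha'}{2L}.
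\end{equation}
We compare this with \eqref{expect}. As $\alpha'$ is arbitrary,
\begin{equation}
\nu_{\rm w}=\frac1{2L},\qquad \nu_{\rm c}=\frac{3L}{16}-\frac18\sum_{k=1}^{L-1}m_k\frac{1+\xi_k}{1-\xi_k}.
\end{equation}
By \eqref{loops} this proves \eqref{KL} and \eqref{WL}.

\subsection{Proof of the expansion \eqref{Kmain}}

We split each term of the sum in \eqref{KL} as $m_k+2m_k\xi_k/(1-\xi_k)$. The function $m$ is smooth on $[0,\pi]$ and vanishes at both ends, with $m'(0)=-m'(\pi)=\sqrt3$. Moreover
\[
\int_0^\pi m(\theta)\,{\rm d}\theta=\int_{-1}^1\sqrt{4-y^2}\,{\rm d}y=\frac{2\pi}3+\sqrt3 .
\]
The Euler--Maclaurin formula gives
\begin{equation}
\sum_{k=1}^{L-1}m_k=\Bigl(\frac23+\frac{\sqrt3}\pi\Bigr)L-\frac{\sqrt3\,\pi}{6L}+O(L^{-3}).
\label{EM}
\end{equation}

The second part is symmetric under $k\to L-k$. On $[0,\pi/2]$ we have
\[
0\leq\beta(\theta)\leq\frac1{1+\sqrt3\sin\theta}\leq\e^{-\theta/2},
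\]
so that $|\xi_k|\leq\e^{-\pi k/2}$ for $k\leq L/2$. The terms with $\sqrt L<k\leq L/2$ are thus negligible. Since $\beta(\theta)\beta(-\theta)=1$, the function $\log\beta$ is odd near $0$, and $\log\beta=-\sqrt3\,\theta+O(\theta^3)$. For $k\leq\sqrt L$ it follows that
\[
\xi_k=q^k\bigl(1+O(k^3/L^2)\bigr),\qquad m_k=\frac{\sqrt3\,\pi k}L\bigl(1+O(k^2/L^2)\bigr),\qquad q=-\e^{-\sqrt3\,\pi}.
\]
Hence
\begin{equation}
\sum_{k=1}^{L-1}\frac{2m_k\xi_k}{1-\xi_k}=\frac{4\sqrt3\,\pi}L\sum_{k\geq1}\frac{kq^k}{1-q^k}+O(L^{-3}).
\label{tail}
\end{equation}

Now $q=\e^{2\pi\ii\tau}$ with $\tau=\e^{\ii\pi/3}$. The $1/L$ terms of \eqref{EM} and \eqref{tail} add up to $-\sqrt3\,\pi E_2(\tau)/(6L)$, where
\[
E_2(\tau)=1-24\sum_{k\geq1}\frac{kq^k}{1-q^k}
\]
is the Eisenstein series of weight two. It has period one and satisfies $E_2(-1/\tau)=\tau^2E_2(\tau)+6\tau/(\pi\ii)$, see \cite{Zagier}. For our $\tau$ we have $-1/\tau=\tau-1$, and so $E_2(\tau)=2\sqrt3/\pi$. We conclude that
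\[
\sum_{k=1}^{L-1}m_k\frac{1+\xi_k}{1-\xi_k}=\Bigl(\frac23+\frac{\sqrt3}\pi\Bigr)L-\frac1L+O(L^{-3}).
\]
Inserting this in \eqref{KL} and using \eqref{Klim} proves \eqref{Kmain}.

\section{Conclusion}

We have computed the density of clusters in critical site percolation on the triangular lattice, for the plane and for all cylinders of circumference $L\geq2$. The value $5/96-\sqrt3/(16\pi)$ lies within the error bar of the best numerical estimate. Of the universal correction $5/(16L^2)$, the wrapping clusters account for exactly $1/(4L^2)$ at every $L$. The rest comes from an Eisenstein series evaluated at the modulus of the triangular lattice.

Two features made the calculation possible. The function $Q$ is a difference of two products, so its zeros are explicit. In addition, at $\lambda=\pi/3$ the linearised functional relations become a single interpolation problem in $\e^{6\ii w}$. Both features are special to this model, and the method gives no information about site percolation on the square lattice.

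\appendix

\section{The triangle identity}
\label{app}

We deduce \eqref{tri} from the Yang--Baxter equation. Let $P$ be the map from two lines to one which is zero if the second line is occupied, and otherwise keeps the first line, with weight $1$ if it is empty and $1/x$ if it is occupied. Then $PV^\dagger=1$. Take \eqref{ybe} with middle parameter $u+2\lambda$, insert $\R(2\lambda)=\rho_1(\lambda)V^\dagger V$ and apply $P_2$. This gives
\[
V_2\,\R_1(u+2\lambda)\R_2(u)=\bigl[P_2\,\R_1(u)\R_2(u+2\lambda)V_1^\dagger\bigr]\,V_1 .
\]
The operator in square brackets maps two lines to two lines, so it is a combination of the nine tiles. With $\rho_i=\rho_i(u)$ and $\bar\rho_i=\rho_i(u+2\lambda)$, its coefficients are as follows.
\[
\begin{array}{ll@{\;=\;}l}
\text{no arc}&\rho_1\bar\rho_1+nx\,\rho_3\bar\rho_2&\kappa(u)\rho_1(u+\lambda)\\
\text{WN}&x(\rho_2\bar\rho_1+\rho_4\bar\rho_2)&\kappa(u)\rho_2(u+\lambda)\\
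\text{SE}&x^{-1}\rho_2\bar\rho_4+\rho_4\bar\rho_3&\kappa(u)\rho_2(u+\lambda)\\
\text{SW}&x(\rho_1\bar\rho_3+\rho_3\bar\rho_4)&\kappa(u)\rho_3(u+\lambda)\\
\text{NE}&x^{-1}\rho_3\bar\rho_1+(\rho_5+n\rho_6)\bar\rho_2&\kappa(u)\rho_3(u+\lambda)\\
\text{WE}&\rho_4\bar\rho_1+\rho_2\bar\rho_2&\kappa(u)\rho_4(u+\lambda)\\
\text{SN}&\rho_4\bar\rho_4+x\,\rho_2\bar\rho_3&\kappa(u)\rho_4(u+\lambda)\\
\text{WN and SE}&\rho_5\bar\rho_4&\kappa(u)\rho_5(u+\lambda)\\
\text{SW and NE}&\rho_6\bar\rho_4+\rho_3\bar\rho_3&\kappa(u)\rho_6(u+\lambda)
\end{array}
\]
Each equality relates trigonometric polynomials in $u$ of fixed parity and degree at most four. For generic $\lambda$ it is verified by comparing the two sides at $u=0,\lambda,3\lambda,-2\lambda$ and at leading order as $u\to\ii\infty$, and it extends to the other values of $\lambda$ by continuity. The bracket therefore equals $\kappa(u)\R(u+\lambda)$, which is \eqref{tri}.

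\begin{thebibliography}{99}

\bibitem{SE} M.F.~Sykes and J.W.~Essam, \textit{Exact critical percolation probabilities for site and bond problems in two dimensions}, J.~Math.~Phys. \textbf{5} (1964), 1117--1127.

\bibitem{TL} H.N.V.~Temperley and E.H.~Lieb, \textit{Relations between the `percolation' and `colouring' problem and other graph-theoretical problems associated with regular planar lattices}, Proc.~R.~Soc.~Lond.~A \textbf{322} (1971), 251--280.

\bibitem{BTA} R.J.~Baxter, H.N.V.~Temperley and S.E.~Ashley, \textit{Triangular Potts model at its transition temperature, and related models}, Proc.~R.~Soc.~Lond.~A \textbf{358} (1978), 535--559.

\bibitem{Smirnov} S.~Smirnov, \textit{Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits}, C.~R.~Acad.~Sci.~Paris \textbf{333} (2001), 239--244.

\bibitem{ZFA} R.M.~Ziff, S.R.~Finch and V.S.~Adamchik, \textit{Universality of finite-size corrections to the number of critical percolation clusters}, Phys.~Rev.~Lett. \textbf{79} (1997), 3447--3450.

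\bibitem{MJZ} S.~Mertens, I.~Jensen and R.M.~Ziff, \textit{Universal features of cluster numbers in percolation}, Phys.~Rev.~E \textbf{96} (2017), 052119.

\bibitem{KZ} P.~Kleban and R.M.~Ziff, \textit{Exact results at the two-dimensional percolation point}, Phys.~Rev.~B \textbf{57} (1998), R8075.

\bibitem{GNP} J.~de Gier, B.~Nienhuis and A.~Ponsaing, \textit{Exact spin quantum Hall current between boundaries of a lattice strip}, \texttt{arXiv:1004.4037}.

\bibitem{GN} A.~Garbali and B.~Nienhuis, \textit{The dilute Temperley--Lieb O($n=1$) loop model on a semi infinite strip: the sum rule}, \texttt{arXiv:1411.7160}.

\bibitem{FN} G.Z.~Feh\'er and B.~Nienhuis, \textit{Currents in the dilute O($n=1$) model}, preprint (2015).

\bibitem{Pov} A.M.~Povolotsky, \textit{Exact densities of loops in O(1) dense loop model and of clusters in critical percolation on a cylinder}, J.~Phys.~A \textbf{54} (2021), 22LT01.

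\bibitem{Bax86} R.J.~Baxter, \textit{$q$ colourings of the triangular lattice}, J.~Phys.~A \textbf{19} (1986), 2821--2839.

\bibitem{MKP} A.~Morin-Duchesne, A.~Kl\"umper and P.A.~Pearce, \textit{Critical site percolation on the triangular lattice: from integrability to conformal partition functions}, J.~Stat.~Mech. (2023), 043103.

\bibitem{Nien90} B.~Nienhuis, \textit{Critical and multicritical O($n$) models}, Physica A \textbf{163} (1990), 152--157.

\bibitem{MP} A.~Morin-Duchesne and P.A.~Pearce, \textit{Fusion hierarchies, $T$-systems and $Y$-systems for the dilute $A_2^{(2)}$ loop models}, J.~Stat.~Mech. (2019), 094007.

\bibitem{Kauf} L.H.~Kauffman, \textit{State models and the Jones polynomial}, Topology \textbf{26} (1987), 395--407.

\bibitem{WYCS} Y.~Wang, W.-L.~Yang, J.~Cao and K.~Shi, \textit{Off-Diagonal Bethe Ansatz for Exactly Solvable Models} (Springer, 2015).

\bibitem{VR} V.I.~Vichirko and N.Yu.~Reshetikhin, \textit{Excitation spectrum of the anisotropic generalization of an $SU_3$ magnet}, Theor.~Math.~Phys. \textbf{56} (1983), 805--812.

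\bibitem{Zagier} D.~Zagier, \textit{Elliptic modular forms and their applications}, in The 1-2-3 of Modular Forms (Springer, 2008), 1--103.

\end{thebibliography}
\end{document}
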